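\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\dee}{\mathrm{d}}
\newcommand{\ep}{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Power-law spectra and the Kraichnan exponent for the randomly forced 2D Navier-Stokes equations with friction}
\author{Claude}
\date{Autonomous unpublished manuscript}
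\maketitle

\begin{abstract}
We prove two-sided power-law bounds, uniform in the viscosity, for the stationary statistics of the 2D Navier-Stokes equations on $\T^2$ with linear friction $\alpha$ and bounded random kicks, which may act on as few as six Fourier modes. For every $\alpha>0$ the vorticity is H\"older continuous uniformly in time and viscosity, so the energy spectrum is steeper than $k^{-3}$ by a power. For fixed forcing and weak friction the spectral exponent is at most $4+o(1)$, and vorticity increments are intermittent. If a kick has positive probability of acting on the lowest modes alone, as happens when the modes are switched on and off independently, the exponent lies between $3$ and $3+C/\log(1/\alpha)$. For such forces the Kraichnan-Batchelor exponent of the enstrophy cascade is therefore attained in the limit of weak friction. No hypothesis is made on the solutions.
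\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

In two-dimensional turbulence, enstrophy injected at large scales is expected to cascade to small scales, producing the energy spectrum $E(k)\sim k^{-3}$ of Kraichnan \cite{Kr} and Batchelor \cite{Ba}. Experiments and simulations usually reach a steady state with the help of a linear (Ekman) friction. The standard model is
\begin{equation}\label{eq:NS}
\partial_t\omega_t+u_t\cdot\nabla\omega_t+\alpha\omega_t=\nu\Delta\omega_t+f,\qquad u_t=\nabla^\perp\Delta^{-1}\omega_t ,
\end{equation}
with $f$ a random large-scale force. For $\nu\to0$, the physics literature predicts $E(k)\sim k^{-3-\zeta}$ with a correction $\zeta>0$ that vanishes as $\alpha\to0$. It also predicts that vorticity increments are intermittent \cite{NOAG,Be,BCMV}.

These predictions treat the vorticity as a passive scalar stretched by a chaotic Lagrangian flow. For scalars that really are passive, and at fixed viscosity, this mechanism was made rigorous by Bedrossian, Blumenthal and Punshon-Smith. They proved exponential mixing by the stochastic Navier-Stokes equations \cite{BBPS} and used it to obtain the cumulative Batchelor spectrum \cite{BBPS2}. The present paper treats the vorticity itself, as the viscosity vanishes. For a class of fixed large-scale forces and all small $\alpha$, we prove (see Corollary \ref{cor:spec})
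\begin{equation}\label{eq:spec}
c_\alpha N^{-2-\frac{C}{\log(1/\alpha)}}\ \le\ \sum_{|k|\ge N}\E|\hat u(k)|^2\ \le\ C_\alpha N^{-2-2h},\qquad 1\le N<\nu^{-\sigma},
\end{equation}
where $h,\sigma>0$ and all constants are independent of $\nu$. This is the integrated form of $E(k)\sim k^{-3-\zeta}$ with $0<\zeta\le C/\log(1/\alpha)$.

\subsection{The fluid model}

We work with mean-zero vorticity on $\T^2=\R^2/2\pi\Z^2$, with $\alpha\in(0,1]$ and $\nu\in[0,1]$. The force is a sequence of random kicks, as in \cite{KS}:
\[
f=\sum_{n\in\Z}f_n(x)\,\delta(t-n).
\]
Thus $\omega_t$ solves the unforced equation between integer times, and $\omega_n=\omega_{n-}+f_n$. For $\nu=0$ we use Yudovich solutions \cite{MB}.

\begin{assumption}[Bounded kicks]\label{a:bdd}
The $f_n$ are independent and identically distributed. They have zero spatial mean, $\E f_n=0$, and $\|f_n\|_{L^\infty}+\|\nabla f_n\|_{L^\infty}\le F$ for a constant $F$.
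\end{assumption}

Let $E_1=\operatorname{span}\{\cos x_1,\sin x_1,\cos x_2,\sin x_2\}$ be the \emph{lowest shell}. Let $\Pi$ be the orthogonal projection onto it, and $\Pi^\perp=\mathrm{Id}-\Pi$. For a trigonometric polynomial $g$ we write $|g|$ for the Euclidean norm of its sine and cosine coefficients.

\begin{assumption}[Low mode non-degeneracy]\label{a:nd}
There are $b,c_0\in(0,1]$, $d\ge0$ and $k_*\in\Z^2$ with $|k_*|>1$ such that:
\begin{itemize}
\item[(i)] the support of the law of $f_n$ in $C^0(\T^2)$ contains the ball of radius $b$ in
\[
E_*=E_1\oplus\operatorname{span}\{\cos(k_*\cdot x),\sin(k_*\cdot x)\};
\]
\item[(ii)] for all Borel sets $U\subset\{g\in E_1:|g|\le b\}$ and all $\delta\in(0,1)$,
\[
\PP\big(\Pi f_n\in U,\ \|\Pi^\perp f_n\|_{L^\infty}\le\delta\big)\ge c_0\,\delta^d\operatorname{Leb}(U).
\]
\end{itemize}
\end{assumption}

\begin{remark}[Basic example]
Let $f_n=\sum_{i=1}^M b_i\xi_{n,i}e_i$, where $b_i\neq0$ and the $e_i$ are distinct real Fourier modes whose span contains $E_*$. Let the $\xi_{n,i}$ be independent, each uniform on $[-1,1]$ with probability $\vartheta\in(0,1]$ and zero otherwise. Both assumptions hold. One can take $d=0$ for every $\vartheta<1$, and $d=M-4$ for $\vartheta=1$.
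\end{remark}

A \emph{stationary solution} is a solution on the whole time axis such that $(\omega_n,f_n)_{n\in\Z}$ is stationary, $\omega_n\in L^\infty$, and $f_n$ is independent of $(\omega_j,f_j)_{j<n}$. Such solutions exist by the Krylov-Bogolyubov argument, and we do not need their law to be unique. By the maximum principle, almost surely
\begin{equation}\label{eq:Linfty}
\|\omega_t\|_{L^\infty}\le F/(1-e^{-\alpha})\le 2F/\alpha\qquad\text{for all }t.
\end{equation}
We write $\omega=\omega_0$ and $u=u_0$, normalize $\dee x$ to have mass one, and define the structure functions
\[
S_p(r)=\sup_{|y|\le r}\E\int|\omega(x+y)-\omega(x)|^p\,\dee x .
\]

\subsection{Main results and discussion}

The first result says that any amount of friction steepens the spectrum by a power.

\begin{theorem}\label{thm:upper}
Suppose Assumption \ref{a:bdd} holds, and let $\alpha\in(0,1]$. There are $\Lambda<\infty$ and $h>0$, depending only on $\alpha$ and $F$, such that every stationary solution with $\nu\in[0,1]$ almost surely satisfies
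\[
\|\nabla u_t\|_{L^\infty}\le\Lambda,\qquad |\omega_t(x)-\omega_t(y)|\le\Lambda|x-y|^h\qquad\text{for all }t,x,y .
\]
In particular $S_p(r)\le\Lambda^pr^{hp}$.
\end{theorem}

The main result is the complementary lower bound.

\begin{theorem}\label{thm:lower}
Suppose Assumptions \ref{a:bdd} and \ref{a:nd} hold. There is a constant $C$, depending only on the law of the kicks, with the following property. Fix $\eta>0$ and let $\alpha$ be sufficiently small. Then there are $\nu_0,\sigma>0$, and for each $p\ge1$ a constant $c_{\alpha,p}>0$, such that every stationary solution with $0\le\nu\le\nu_0$ satisfies
\[
S_p(r)\ge c_{\alpha,p}\,r^{\zeta_p}\qquad\text{for all }\nu^\sigma<r\le1 ,
\]
where
\begin{itemize}
\item[(i)] $\zeta_p=1+\eta+C\alpha^2p$ in general;
\item[(ii)] $\zeta_p=C\,\dfrac{1+\alpha p}{\log(1/\alpha)}$ if $d=0$.
\end{itemize}
\end{theorem}

For $\nu=0$, part (i) gives $\E\|u\|_{H^s}^2=\infty$ for $s>\frac32+o(1)$ as $\alpha\to0$. In this sense the spectrum is no steeper than Saffman's $k^{-4}$ \cite{Sa}, up to $o(1)$ in the exponent. Part (ii) determines the limiting exponent.

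\begin{corollary}[Kraichnan's exponent]\label{cor:spec}
Suppose Assumptions \ref{a:bdd} and \ref{a:nd} hold with $d=0$. For all sufficiently small $\alpha$ there are $\nu_0,\sigma,h,c_\alpha,C_\alpha>0$ such that \eqref{eq:spec} holds for every stationary solution with $0\le\nu\le\nu_0$. The constant $C$ in \eqref{eq:spec} depends only on the law of the kicks.
\end{corollary}

The last result shows that vorticity increments are not statistically self-similar.

\begin{theorem}[Intermittency]\label{thm:int}
Suppose Assumptions \ref{a:bdd} and \ref{a:nd} hold, $\nu=0$, and $\alpha$ is sufficiently small. For a stationary solution, let $\operatorname{med}(r)$ be the supremum over $|y|\le r$ of the median of $|\omega(x+y)-\omega(x)|$ under $\PP\times\dee x$. Then for $0<r\le1$ and $p\ge\alpha^{-2}$,
\[
\operatorname{med}(r)\le C_\alpha r^{c\alpha^{3/2}},\qquad S_p(r)^{1/p}\ge c_{\alpha,p}\,r^{C\alpha^2},
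\]
with $c,C>0$ independent of $\alpha$. Hence $S_p(r)^{1/p}/\operatorname{med}(r)$ diverges at least like a power of $1/r$.
\end{theorem}

To our knowledge, no unconditional power-law lower bound on the stationary spectrum of \eqref{eq:NS} with smooth forcing was known in the inviscid limit. Earlier rigorous work includes constraints derived from conservation laws \cite{Ey}, flux laws under a hypothesis of anomalous dissipation \cite{BCPW}, the vanishing of the viscous enstrophy dissipation when $\alpha>0$ \cite{CR}, and the existence of stationary measures with bounded vorticity when $\nu=0$ \cite{BF}. Bai, Feng and Zhao \cite{BFZ} prove a uniform Lipschitz bound on the vorticity, and exponential ergodicity, when the friction is large. Theorem \ref{thm:upper} gives less regularity but holds for all $\alpha$. Sharp two-sided scaling laws are known for the Burgers equation \cite{Bo}.

On the scalar side, the mixing theorem of \cite{BBPS} has been extended to degenerate forcing \cite{CoRo} and to weakly active scalars in a hyperviscous fluid \cite{ACF}. Batchelor spectra for passive scalars stirred by strong alternating shears are obtained in \cite{LM,BC}. In these works the velocity field is prescribed or has a fixed viscosity.

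\begin{remark}[The role of $k_*$]\label{rmk:shell}
Some forcing outside $E_1$ is necessary. The nonlinearity vanishes on $E_1$, and if all kicks lie in $E_1$ then so does every stationary solution. This is Marchioro's example of absence of turbulence \cite{Ma}. The Lagrangian flow of such a solution can stretch exponentially while the vorticity stays smooth. Stretching alone therefore does not imply a cascade for an active scalar.
\end{remark}

\begin{remark}[What is not proved]
We do not identify the exact exponents at fixed $\alpha$, and we obtain the limit $3$ only when $d=0$. The lowest shell must be forced, and Gaussian forces are not covered. The lower bounds concern ensemble averages, and their prefactors are not uniform in $\alpha$. In Theorem \ref{thm:lower}(ii), the bound at scale $r$ comes from a set of forcing histories whose probability we bound below only by $c_\alpha r^{C/\log(1/\alpha)}$.
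\end{remark}

\section{Outline of the proof}

\subsection{Regularity from loss of memory}

Bounded vorticity gives only a log-Lipschitz velocity, which permits double exponential separation of particles. With friction, however, old vorticity has small amplitude, and recent vorticity has not had time to reach very small scales. The coefficient of the logarithm is therefore small at small scales. A second use of this observation removes the logarithm. This is done in Section \ref{sec:reg}.

\subsection{Stirring by the lowest shell}

For the lower bounds we consider histories in which the solution stays close to $E_1$. If $\omega_0=g\in E_1$ and $\nu=0$, then $u_t=-e^{-\alpha t}\nabla^\perp g$ until the next kick. The following definition lists what we need from such flows.

\begin{definition}\label{def:prot}
Fix $\alpha$. A \emph{stirring protocol} consists of states $g_0,g_1\in E_1$, two families $\Cc_0,\Cc_1$ of arcs, and numbers $\rho\in(0,b/8]$, $\ep\in(0,1]$, $m\in\mathbb N$ and $\lambda_+\ge\lambda_-\ge100$. Indices are taken modulo $2$. The arcs are $C^1$ graphs $\gamma(a)=(a,\gamma^{(2)}(a))$ over a fixed compact interval $I$ of length less than one, with uniformly bounded slopes. We require:
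\begin{itemize}
\item[(a)] $\alpha|g_0|\le b/2$ and $|g_{j+1}-e^{-\alpha}g_j|\le b/2$.
\item[(b)] $\Cc_0$ contains a straight segment and all its small vertical translates.
\item[(c)] Let $g\in E_1$ with $|g-g_j|\le\rho$. Let $\Phi$ be the time-one flow of a field $v_t$ with
\[
\sup_{0\le t<1}\|v_t+e^{-\alpha t}\nabla^\perp g\|_{C^1}\le\ep .
\]
Then for each $\gamma\in\Cc_{j+1}$ there are $m$ maps $\chi\in C^1(I;I)$ with disjoint images such that
\[
\lambda_+^{-1}\le|\chi'|\le\lambda_-^{-1},\qquad \Phi^{-1}\circ\gamma\circ\chi\in\Cc_j .
\]
\end{itemize}
\end{definition}

The exponent produced by a protocol is the ratio of what is lost in one step (amplitude, area and probability) to the stretching gained.

\begin{proposition}\label{prop:lower}
Suppose Assumptions \ref{a:bdd} and \ref{a:nd} hold, and fix $\alpha$ and a stirring protocol. Then the conclusion of Theorem \ref{thm:lower} holds with
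\begin{equation}\label{eq:zeta}
\zeta_p=\frac{1}{\log\lambda_-}\Big(p\alpha+\log\frac{\lambda_+^2}{m\lambda_-}+\log\frac1q\Big),\qquad q=c\rho^4\big(c\,\alpha^{14}\rho^2\ep^2\big)^d ,
\end{equation}
where $c>0$ depends only on the law of the kicks.
\end{proposition}

Kicks of size one can sustain a flow of amplitude $1/\alpha$. In Section \ref{sec:prot} we use this in two ways.

\begin{proposition}\label{prop:prot}
Let $A=b/(4\alpha)$.
\begin{itemize}
\item[(i)] For each $\eta\in(0,\frac12)$ and all small $\alpha$ there is a protocol with $m=1$, $\lambda_\pm=e^{(1\pm\eta)A}$, $\rho=b/8$ and $\ep=1$.
\item[(ii)] There are $c,C,\rho>0$, depending only on $b$, such that for all small $\alpha$ there is a protocol with this $\rho$, some $\ep>0$, and
\[
m\ge c\sqrt A,\qquad \lambda_-=c\sqrt A,\qquad \lambda_+=C\sqrt A .
\]
\end{itemize}
\end{proposition}

The first protocol holds a strong hyperbolic point in place. The second holds a strong shear in place and works near the line where the shear velocity vanishes. There a kick of size one changes the streamlines completely, and particles circle the torus about $\sqrt A$ times before the next kick. When $d=0$, the stretching per step thus diverges as $\alpha\to0$, while the losses of area and probability stay bounded.

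\subsection{Ruling out cancellation}

By Remark \ref{rmk:shell}, we must show that the forcing and the feedback of the vorticity do not cancel the small scales created by stretching. We start the protocol from a state containing a weak, rapidly oscillating wave. Its increments are much larger than those generated by the velocity it induces, so they survive. The next proposition shows that such states occur, although only low modes need be forced.

\begin{proposition}\label{prop:seed}
Suppose Assumptions \ref{a:bdd} and \ref{a:nd} hold. Fix $\alpha$, a state $g\in E_1$ with $\alpha|g|\le b/2$, a mean-zero $w\in C^0(\T^2)$, and $\eta>0$. For each sufficiently small $s>0$ there are $\nu_0,c_s>0$ such that every stationary solution with $\nu\le\nu_0$ satisfies
\[
\PP\big(\|\omega_0-g-sw\|_{L^\infty}\le\eta s\big)\ge c_s .
\]
\end{proposition}

Several ingredients are classical. The stability of $E_1$ comes from the difference of enstrophy and energy, as in \cite{Ar,Ma}. Growth of vorticity gradients near a stable hyperbolic Euler flow is studied in \cite{De,Zl}. The second protocol is a horseshoe of linked twist type \cite{Dev}. The passage from low to high modes in Proposition \ref{prop:seed} is a linear version of the bracket arguments in \cite{EM,AS}.

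\subsection{Notation}

Constants $C,c$ depend only on the law of the kicks. Constants $C_\alpha,c_\alpha$ may also depend on $\alpha$ and on the protocol. No constant depends on $\nu$, on $r$ or on the choice of stationary solution. We write $\nabla^\perp=(-\partial_2,\partial_1)$ and $\|\cdot\|_p=\|\cdot\|_{L^p}$, and $|x-y|$ is the distance on $\T^2$. For a mean-zero function $\theta$ we set
\[
u[\theta]=\nabla^\perp\Delta^{-1}\theta,\qquad \Omega_n(\theta)=\sup_{|x-y|\le e^{-n}}|\theta(x)-\theta(y)| .
\]
Finally, $\tau=(1-e^{-\alpha})/\alpha\in[\frac12,1]$.

\section{Uniform regularity: proof of Theorem \ref{thm:upper}}\label{sec:reg}

We use the Biot-Savart estimate
\begin{equation}\label{eq:BS}
|u[\theta](x)-u[\theta](y)|\le C|x-y|\Big(\|\theta\|_\infty+\sum_{1\le n\le\log(1/|x-y|)}\Omega_n(\theta)\Big).
\end{equation}
To see this, note that the Littlewood-Paley piece of $u[\theta]$ at frequency $e^n$ has gradient at most $C\Omega_n(\theta)$ and size at most $Ce^{-n}\|\theta\|_\infty$. Use the first bound for $n\le\log(1/|x-y|)$ and the second for larger $n$.

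Fix a realization satisfying \eqref{eq:Linfty}. Let $W$ be an auxiliary planar Brownian motion, and for $s\le t$ let
\begin{equation}\label{eq:X}
X_s(x)=x-\int_s^tu_{s'}(X_{s'}(x))\,\dee s'+\sqrt{2\nu}\,W_{t-s}.
\end{equation}
This equation is well posed since $u$ is log-Lipschitz. The Feynman-Kac formula gives
\begin{equation}\label{eq:FK}
\omega_t(x)=\E_W\sum_{j\le t}e^{-\alpha(t-j)}f_j(X_j(x)).
\end{equation}
The noise cancels in $X_s(x)-X_s(y)$, so the estimates below do not involve $\nu$.

\begin{lemma}\label{lem:mod}
Let $B,\kappa>0$ and $T\in[0,\infty]$. Suppose that for $t-T\le s\le t$,
\begin{equation}\label{eq:LL}
|u_s(x)-u_s(y)|\le|x-y|\Big(B+\kappa\log^+\frac1{|x-y|}\Big).
\end{equation}
Then for $n\ge1$,
\[
\Omega_n(\omega_t)\le\frac C\alpha\bigg(e^{-\sqrt n}+\Big(\frac{B+\kappa\sqrt n}{B+\kappa n}\Big)^{\alpha/\kappa}+e^{-\alpha T}\bigg).
\]
\end{lemma}

\begin{proof}
Let $0<|x-y|\le e^{-n}$ and $L_s=-\log|X_s(x)-X_s(y)|$. While $L_s\ge0$ and $s\ge t-T$, we have $|\dot L_s|\le B+\kappa L_s$. Hence $L_s\ge\sqrt n$ for $t-T'\le s\le t$, where
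\[
T'=\min\Big(T,\ \frac1\kappa\log\frac{B+\kappa n}{B+\kappa\sqrt n}\Big).
\]
In \eqref{eq:FK}, the kicks with $j\ge t-T'$ contribute at most $C\alpha^{-1}e^{-\sqrt n}$ to $|\omega_t(x)-\omega_t(y)|$. The others contribute at most $C\alpha^{-1}e^{-\alpha T'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By \eqref{eq:Linfty} and \eqref{eq:BS}, the bound \eqref{eq:LL} holds at all times with $B=\kappa=C/\alpha$. Lemma \ref{lem:mod} shows that $\sup_t\Omega_n(\omega_t)\to0$ as $n\to\infty$, at a rate depending only on $\alpha$ and $F$.

Inserting this into \eqref{eq:BS}, we find that \eqref{eq:LL} holds at all times with $\kappa=\alpha/4$ and some $B=B(\alpha,F)$. Lemma \ref{lem:mod} now gives $\sup_t\Omega_n(\omega_t)\le C_\alpha n^{-2}$. This is summable, so \eqref{eq:BS} yields $\|\nabla u_t\|_\infty\le\Lambda$ for some $\Lambda=\Lambda(\alpha,F)\ge1$.

It follows that $|X_j(x)-X_j(y)|\le e^{\Lambda(t-j)}|x-y|$. Set $h=\alpha/(2\Lambda)$. Since $|f_j(x)-f_j(y)|\le2F|x-y|^h$, formula \eqref{eq:FK} gives
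\[
|\omega_t(x)-\omega_t(y)|\le2F|x-y|^h\sum_{j\le t}e^{-\alpha(t-j)/2}\le C\alpha^{-1}|x-y|^h .
\]
Enlarging $\Lambda$ completes the proof.
\end{proof}

\section{Dynamics near the lowest shell}

\subsection{Stability}

Write $\bar\omega_t=\Pi\omega_t$ and $\theta_t=\Pi^\perp\omega_t$. Since $u[\bar\omega]=-\nabla^\perp\bar\omega$, we have $u\cdot\nabla\omega=u\cdot\nabla\theta+u[\theta]\cdot\nabla\bar\omega$. Therefore, between kicks,
\begin{equation}\label{eq:split}
(\partial_t+\alpha+\nu)\bar\omega=-R,\qquad (\partial_t+u\cdot\nabla+\alpha-\nu\Delta)\theta=G,
\end{equation}
where $R=\Pi(u\cdot\nabla\theta+u[\theta]\cdot\nabla\bar\omega)$ and $G=R-u[\theta]\cdot\nabla\bar\omega$. By \eqref{eq:Linfty}, integration by parts, and the embeddings $H^1\subset L^4$ and $W^{1,4}\subset C^{1/2}$,
\begin{equation}\label{eq:G}
|R|+\|G\|_4\le C\alpha^{-1}\|\theta\|_2,\qquad \|G\|_{C^{1/2}}\le C\alpha^{-1}\|\theta\|_4 .
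\end{equation}

\begin{lemma}\label{lem:stab}
Let $\delta\le c\alpha^6$ and $t\ge0$. Suppose that a realization of a stationary solution satisfies $\|\theta_0\|_\infty\le\delta$, and $\|\Pi^\perp f_i\|_\infty\le\delta$ for $1\le i\le t$. Then, with $j=\lfloor t\rfloor$,
\begin{align}
\|G_t\|_{C^{1/2}}&\le C\alpha^{-4}\delta,\label{eq:st1}\\
|\bar\omega_t-e^{-\alpha(t-j)}\bar\omega_j|&\le C\alpha^{-2}\delta+C_\alpha\nu,\label{eq:st2}\\
\|u_t+e^{-\alpha(t-j)}\nabla^\perp\bar\omega_j\|_{C^1}&\le C\alpha^{-7}\sqrt\delta+C_\alpha\min(\delta,e^{-\alpha t})^{1/2}+C_\alpha\nu .\label{eq:st3}
\end{align}
\end{lemma}

\begin{proof}
The quantity
\[
Q^2=\|\omega\|_2^2-\|u\|_2^2=\sum_{|k|>1}(1-|k|^{-2})|\hat\omega(k)|^2
\]
defines a norm $Q$ of $\theta$ that is equivalent to $\|\theta\|_2$. The energy and enstrophy identities give $\frac{\dee}{\dee t}Q^2\le-2\alpha Q^2$ between kicks. Each kick increases $Q$ by at most $\delta$. Thus $\|\theta\|_2\le C\delta/\alpha$ on $[0,t]$.

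Now apply the $L^4$ and $L^\infty$ estimates for the second equation in \eqref{eq:split}, using \eqref{eq:G}. On $[0,t]$ we obtain in turn
\[
|R|+\|G\|_4\le C\alpha^{-2}\delta,\quad \|\theta\|_4\le C\alpha^{-3}\delta,\quad \|G\|_{C^{1/2}}\le C\alpha^{-4}\delta,\quad \|\theta\|_\infty\le C\alpha^{-5}\delta .
\]
This proves \eqref{eq:st1} and \eqref{eq:st2}.

Since $\delta\le c\alpha^6$, estimate \eqref{eq:BS} shows that \eqref{eq:LL} holds on $[0,t]$ with $B=C/\alpha$ and $\kappa=\alpha/4$. Also $\Omega_n(\bar\omega_t)\le C\alpha^{-1}e^{-n}$. Lemma \ref{lem:mod} therefore gives
\[
\Omega_n(\theta_t)\le C\alpha^{-9}n^{-2}+C\alpha^{-1}e^{-\alpha t}.
\]
In addition $\Omega_n(\theta_t)\le C\alpha^{-5}\delta$, and $\Omega_n(\theta_t)\le C_\alpha e^{-hn}$ by Theorem \ref{thm:upper}. Hence
\begin{align*}
\sum_n\Omega_n(\theta_t)&\le C\sum_n\min(\alpha^{-5}\delta,\alpha^{-9}n^{-2})+C_\alpha\sum_n\min(\delta,e^{-\alpha t},e^{-hn})\\
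&\le C\alpha^{-7}\sqrt\delta+C_\alpha\min(\delta,e^{-\alpha t})^{1/2}.
\end{align*}
Together with \eqref{eq:BS} and \eqref{eq:st2}, this proves \eqref{eq:st3}.
\end{proof}

\subsection{Creating a wave: proof of Proposition \ref{prop:seed}}

Let $\mathbf X$ be the space of continuous mean-zero functions. For $g\in E_1$ set
\[
\mathcal L_g=\nabla^\perp g\cdot\nabla(1+\Delta^{-1}),\qquad U_g=e^{\tau\mathcal L_g}.
\]
The operator $\mathcal L_g$ is a bounded perturbation of a transport operator, so it generates a strongly continuous group on $\mathbf X$. Moreover $U_{-g}=U_g^{-1}$. The linearization of the unforced inviscid equation at the solution $e^{-\alpha t}g$ is $\partial_t\phi+\alpha\phi=e^{-\alpha t}\mathcal L_g\phi$, and its time-one map is $e^{-\alpha}U_g$. Let $\mathcal G$ be the group of finite products of the operators $U_g$ with $|g|<b/2$.

\begin{lemma}\label{lem:dense}
The span of $\mathcal GE_*$ is dense in $\mathbf X$.
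\end{lemma}

\begin{proof}
Let $V$ be the closed complex span. Translations preserve $E_*$ and the ball $\{g\in E_1:|g|<b/2\}$, so they preserve $V$. Hence $V$ contains every Fourier mode that occurs in one of its elements.

Suppose $e^{ik\cdot x}\in V$. Differentiating $U_{sg}e^{ik\cdot x}$ at $s=0$ gives $\mathcal L_ge^{ik\cdot x}\in V$. For $g=\cos x_1$ this function is
\[
-ik_2(1-|k|^{-2})\sin x_1\,e^{ik\cdot x}.
\]
So from a mode $k$ with $|k|>1$ we may pass to $k\pm(1,0)$ if $k_2\ne0$. Likewise we may pass to $k\pm(0,1)$ if $k_1\neq0$.

Starting from $k_*$, we reach a mode with $|k_1|,|k_2|\ge2$. All horizontal moves are allowed in rows with $|k_2|\ge2$, and all vertical moves in columns with $|k_1|\ge2$. We thus reach every $k$ with $\max(|k_1|,|k_2|)\ge2$, and then $(\pm1,\pm1)$. The remaining four modes lie in $E_1\subset V$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:seed}]
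\emph{Step 1: a controlled trajectory.} Let $\psi_0=0,\psi_1,\dots,\psi_{L-1},\psi_L=0$ be states in $E_1$ with $|\psi_i|<b/2$. They form an inviscid trajectory whose kicks $\psi_i-e^{-\alpha}\psi_{i-1}$ have size less than $b$. Add $s\phi_i$ to the $i$-th kick, where $\phi_i\in E_*$. For small $s$ the kicks remain in the support of the law. All data are smooth, so the state at time $L$ is
\[
s\sum_{i=1}^Le^{-\alpha(L-i)}\Gamma_i\phi_i+O(s^2)\quad\text{in }\mathbf X,\qquad \Gamma_L=\mathrm{Id},\quad \Gamma_i=\Gamma_{i+1}U_{\psi_i}.
\]
Since $\mathcal G$ is a group, we can choose $L$ and the $\psi_i$ so that any prescribed finite subset of $\mathcal G$ occurs among the $\Gamma_i$. By Lemma \ref{lem:dense}, the possible coefficients of $s$ are dense in $\mathbf X$.

Continue the unperturbed trajectory through the states $(i/L')g$, $1\le i\le L'$. The required kicks have size at most $|g|/L'+\alpha|g|<b$ if $L'$ is large. This acts on the coefficient of $s$ by a fixed bounded invertible operator. So for all small $s$ there is a smooth inviscid solution $\omega^*$, starting from zero and driven by finitely many kicks $f_i^*$ in the support, whose final state is within $\eta s/2$ of $g+sw$. Shift time so that it is defined on $[-L'',0]$.

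\emph{Step 2: positive probability.} Fix $s$, and let $\varepsilon>0$. Consider the event that $\|f_i-f_i^*\|_\infty\le\varepsilon$ for $-L''<i\le0$, and $\|f_i\|_\infty\le\varepsilon$ for the preceding $\lceil\alpha^{-1}\log(1/\varepsilon)\rceil$ kicks. It has positive probability and depends only on the kicks. On this event $\|\omega_{-L''}\|_\infty\le C_\alpha\varepsilon$.

Between kicks, $u^*=u[\omega^*]$ satisfies
\[
\frac{\dee}{\dee t}\|u-u^*\|_2\le\|\nabla u^*\|_\infty\|u-u^*\|_2+\nu\|\Delta u^*\|_2 .
\]
Hence $\|\omega_0-\omega_0^*\|_{H^{-1}}=O(\varepsilon+\nu)$, with a constant depending only on $\alpha$ and $\omega^*$. By Theorem \ref{thm:upper}, $\omega_0-\omega_0^*$ lies in a fixed compact subset of $\mathbf X$. So $\|\omega_0-\omega_0^*\|_\infty\le\eta s/2$ once $\varepsilon$ and $\nu$ are small.
\end{proof}

\section{Stirring protocols: proof of Proposition \ref{prop:prot}}\label{sec:prot}

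Recall that $A=b/(4\alpha)$ and $-\nabla^\perp g=(\partial_2g,-\partial_1g)$.

\subsection{A hyperbolic point}

Take $g_0=g_1=A(\cos x_1-\cos x_2)$, $\rho=b/8$ and $\ep=1$. Condition (a) of Definition \ref{def:prot} holds, and the velocity of $g_0$ is $A(\sin x_2,\sin x_1)$. Use the coordinates $x_1$ and $y=x_1+x_2$. For a small $\ell>0$ let $I=[-\ell,\ell]$, and let $\Cc_0=\Cc_1$ consist of the graphs $y=y(x_1)$ over $I$ with $|y|\le\ell^2$ and $|y'|\le\ell$. Condition (b) is clear.

Let $\alpha$ be so small that $A\ell^3\ge1$. Any field $v$ as in (c) differs from the velocity of $g_0$ by $O(1)$ in $C^1$. In the box $\{|x_1|\le\ell,\ |y|\le\ell^2\}$, the time-reversed flow of $v$ therefore solves
\[
\dot x_1=A(x_1-y)+O(A\ell^3),\qquad \dot y=-Ay+O(A\ell^3),
\]
and the error terms have gradient $O(A\ell^2)$.

For small $\ell$ this field points inward on $\{|y|=\ell^2\}$ and outward on $\{|x_1|=\ell\}$. Its linearization preserves the cone $\{|\dee y|\le\ell|\dee x_1|\}$, since on the boundary of the cone $\log|\dee y/\dee x_1|$ has derivative $-2A+O(A\ell)$. Inside the cone, $|\dee x_1|$ grows at the exponential rate $A(1+O(\ell))$.

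Thus the part of an arc of $\Cc_0$ that remains in the box for unit time is mapped onto an arc of $\Cc_0$. Its parameter is expanded by $e^{A(1+O(\ell))}$. Choosing $\ell$ small in terms of $\eta$ proves (i).

\subsection{A horseshoe near a stagnation line}

Let $K=\sqrt A$, $\beta=b/8$ and
\[
g_j=-A\cos x_2+(-1)^j\beta\cos x_1 .
\]
Condition (a) holds because $\alpha A+2\beta=b/2$. We will choose $\ell$ small in terms of $\beta$, then $\rho$ small in terms of $\beta\ell$, and then $K$ large. The constants below may depend on $\beta$ and $\ell$, but not on $K$.

\emph{Step 1: rescaling.} Put $Y=Kx_2$. For $|g-g_j|\le\rho$, the time-one flow $\Phi_g$ of $-e^{-\alpha t}\nabla^\perp g$ is the time-$K\tau$ map of the flow $\varphi^t$ of
\[
X_H=(\partial_YH,-\partial_1H),\qquad H(x_1,Y)=g(x_1,Y/K)+A .
\]
On the annulus $\{\frac12\le Y\le\frac32\}$ we have
\begin{equation}\label{eq:pend}
H=\tfrac12Y^2+(-1)^j\beta\cos x_1+O(\rho+K^{-2})\qquad\text{in }C^3 .
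\end{equation}
For $|e-\frac12|\le\frac1{16}$, the level set $\{H=e\}$ in this annulus is a closed graph over $x_1$. The period of the motion along it satisfies
\[
P(e)=\int_0^{2\pi}\frac{\dee x_1}{\partial_YH}\in[c,C],\qquad -P'(e)=\int_0^{2\pi}\frac{\partial_Y^2H}{(\partial_YH)^3}\,\dee x_1\in[c,C].
\]
For every integer $i$ we have $\varphi^{-K\tau}(z)=\varphi^{-K\tau+iP(H(z))}(z)$. Differentiate this at a given point, with $i$ chosen so that the time on the right is bounded. This gives
\begin{equation}\label{eq:twist}
D\Phi_g^{-1}(z)\xi=K\tau\,\frac{P'}{P}(H(z))\,\big(\nabla H(z)\cdot\xi\big)\,X_H(\Phi_g^{-1}z)+O(|\xi|).
\end{equation}

\emph{Step 2: the arcs.} Let $I=[\frac\pi2-\ell,\frac\pi2+\ell]$. Let $\Cc_j$ consist of the graphs $Y=Y(x_1)$ over $I$ with
\[
|Y(\tfrac\pi2)-1|\le\beta\ell/4,\qquad |Y'-(-1)^j\beta|\le\beta/4 .
\]
Condition (b) is clear. Put $\mathcal I=[\frac12-\frac{\beta\ell}8,\frac12+\frac{\beta\ell}8]$. By \eqref{eq:pend}, the level curves $\{H=e\}$ with $e\in\mathcal I$ satisfy the stronger bounds
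\begin{equation}\label{eq:room}
|Y(\tfrac\pi2)-1|\le\beta\ell/6,\qquad |Y'-(-1)^j\beta|\le\beta/8\quad\text{for }|x_1-\tfrac\pi2|\le2\ell .
\end{equation}

Arcs of the other family cross these curves. Indeed, let $\gamma\in\Cc_{j+1}$ and $e(a)=H(\gamma(a))$. Then $e'=-(-1)^j\beta+Y'+O(\ell+\rho+K^{-2})$, so
\[
\beta\le|e'|\le3\beta,\qquad |e(\tfrac\pi2)-\tfrac12|\le\beta\ell/3 .
\]
Hence there is an interval $I'\subset I$ of length at least $\ell/12$ with $e(I')=\mathcal I$.

\emph{Step 3: the branches.} For $a\in I'$ let $z(a)=\Phi_g^{-1}(\gamma(a))$, and lift its first coordinate $z_1$ to $\R$. By \eqref{eq:twist},
\[
cK\le|z_1'|\le CK .
\]
Moreover $H(z(a))\in\mathcal I$, and the slope of $z$ is within $C/K$ of the slope of the level curve through $z(a)$.

It follows that $I'$ contains at least $cK$ disjoint intervals, each of which $z_1$ maps onto a translate of $[\frac\pi2-2\ell,\frac\pi2+2\ell]$ by a multiple of $2\pi$. By \eqref{eq:room}, each of the corresponding pieces of $z$ satisfies the inequalities defining $\Cc_j$, with a fixed margin.

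These properties persist, with adjusted $c$ and $C$, when $\Phi_g^{-1}$ is replaced by a sufficiently $C^1$-close map. The required closeness is uniform in $g$ and $\gamma$. By Gr\"onwall's inequality it holds for $\Phi^{-1}$ in (c), provided that $\ep=\ep(\alpha)$ is small. For the maps $\chi$ we take the branches over $I$ of the inverse of the first coordinate of $\Phi^{-1}\circ\gamma$. This proves (ii). \qed

\section{Lower bounds: proof of Theorem \ref{thm:lower}}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Set $\delta=c\,\alpha^{14}\rho^2\ep^2$ with $c$ small. We will choose, in this order, a large integer $N$, a small $s\le\delta/2$, a large integer $n_0$, a small $s'\le s$, and a small $\nu_0$. Constants $C_*,c_*$ may depend on $\alpha$, the protocol and $N,s,n_0,s'$. The constants $C_\alpha$ do not depend on $N,s,n_0,s'$.

\emph{Step 1: the event.} Put $\delta_j=s'$ for $j\le n_0$ and $\delta_j=\delta$ for $j>n_0$. Let $\mathcal E_n$ be the event that
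\[
\|\theta_0-s\cos(Nx_1)\|_\infty\le\frac s{20},\qquad |\bar\omega_j-g_j|\le\rho\ \ (0\le j\le n),\qquad \|\Pi^\perp f_j\|_\infty\le\delta_j\ \ (1\le j\le n).
\]
Proposition \ref{prop:seed} with $w=\cos(Nx_1)$ gives $\PP(\mathcal E_0)\ge c_*$.

On $\mathcal E_{j-1}$, estimate \eqref{eq:st2} gives $|\bar\omega_{j-}-e^{-\alpha}g_{j-1}|\le2\rho$. By Definition \ref{def:prot}(a), the condition $|\bar\omega_j-g_j|\le\rho$ then asks that $\Pi f_j$ lie in a ball of radius $\rho$ contained in $\{|g|\le b\}$. This ball is determined by the past. By Assumption \ref{a:nd}(ii), $\PP(\mathcal E_j\mid\mathcal E_{j-1})\ge c\rho^4\delta_j^d$. Hence
\begin{equation}\label{eq:prob}
\PP(\mathcal E_n)\ge c_*q^n .
\end{equation}

From now on $n$ is even and we work on $\mathcal E_n$. Apply Lemma \ref{lem:stab} with $2s$ in place of $\delta$ for $t\le n_0$, and with $\delta$ for $t>n_0$. If $s$ is small, $n_0$ is large and $\nu_0$ is small, the right side of \eqref{eq:st3} is at most $\ep$ in both ranges. So Definition \ref{def:prot}(c) applies to the flow of $u$ on each interval $[j,j+1]$, $0\le j<n$. Also, by \eqref{eq:st1},
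\begin{equation}\label{eq:G2}
\|G_t\|_{C^{1/2}}\le C_\alpha s\quad(t\le n_0),\qquad \|G_t\|_{C^{1/2}}\le C_\alpha\quad(t\le n).
\end{equation}

\emph{Step 2: converging pairs.} Let $\gamma$ be one of the segments in Definition \ref{def:prot}(b). Using (c) $n$ times, we obtain $m^n$ maps
\[
\chi=\chi_{n-1}\circ\dots\circ\chi_0:I\to I,\qquad \lambda_+^{-n}\le|\chi'|\le\lambda_-^{-n},
\]
with disjoint images. For each of them there are arcs $\gamma_j\in\Cc_j$, with $\gamma_n=\gamma$, such that the particle at $\gamma_0(a)$ at time $0$ is at $\gamma_j(\chi_{j-1}\circ\dots\circ\chi_0(a))$ at time $j$.

Choose intervals $J,J'\subset I$ whose union has diameter at most $2\pi/N$, with $\cos(Na)\ge\frac12$ on $J$ and $\cos(Na)\le-\frac12$ on $J'$. Let $x_t$ and $x_t'$ be the particles starting from $\gamma_0(a)$ and $\gamma_0(a')$, where $a\in J$ and $a'\in J'$. The slopes of the arcs are bounded and $\|\nabla u_t\|_\infty\le\Lambda$, so
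\begin{equation}\label{eq:conv}
|x_t-x_t'|\le C_\alpha N^{-1}\lambda_-^{-t},\qquad 0\le t\le n .
\end{equation}

\emph{Step 3: the increment survives.} For a particle trajectory $(x_t)$ define
\[
\Theta[x]=sw(x_0)+\int_0^ne^{\alpha t}G_t(x_t)\,\dee t+\sum_{j=1}^ne^{\alpha j}\Pi^\perp f_j(x_j).
\]
By \eqref{eq:split}, $e^{\alpha n}\theta_n(x_n)$ is the $\E_W$-average of the same expression along the paths \eqref{eq:X} ending at $x_n$, with $\theta_0$ in place of $sw$. Gr\"onwall's inequality gives $\E_W\sup_{0\le t\le n}|X_t-x_t|\le C\sqrt{\nu n}\,e^{\Lambda n}$. All the functions in $\Theta$ are bounded in $C^{1/2}$. Therefore
\begin{equation}\label{eq:visc}
\big|e^{\alpha n}\theta_n(x_n)-\Theta[x]\big|\le\frac s{20}+C_*e^{C_*n}\nu^{1/4}\le\frac s{10},
\end{equation}
provided that $\nu\le\nu_0$ and $n\le c_*\log(1/\nu)$. There is no restriction on $n$ when $\nu=0$.

For the pairs of Step 2 we have $w(x_0)-w(x_0')\ge1$. Since $\lambda_-\ge100$, we also have $e^{\alpha t}\lambda_-^{-t/2}\le2^{-t}$. We estimate the integral by \eqref{eq:G2} and \eqref{eq:conv}. For the kicks we use the bound $s'$ when $j\le n_0$, and the Lipschitz bound when $j>n_0$. This gives
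\[
\Theta[x]-\Theta[x']\ge s-C_\alpha sN^{-1/2}-C_\alpha2^{-n_0}-2n_0e^{n_0}s' .
\]
Choose $N$, $n_0$ and $s'$, in the order fixed above, so that each negative term is at most $s/6$ in size. By \eqref{eq:visc}, $\theta_n(x_n)-\theta_n(x_n')\ge se^{-\alpha n}/4$. Finally, $|\bar\omega_n(x_n)-\bar\omega_n(x_n')|\le C_\alpha\lambda_-^{-n}$. So for $C_*\le n\le c_*\log(1/\nu)$,
\begin{equation}\label{eq:jump}
|\omega_n(\gamma(a))-\omega_n(\gamma(a'))|\ge\frac s8e^{-\alpha n}\qquad\text{for }(a,a')\in\chi(J)\times\chi(J').
\end{equation}

\emph{Step 4: counting.} The $m^n$ sets $\chi(J)\times\chi(J')$ are disjoint. Each has area at least $c_*\lambda_+^{-2n}$ and lies in $\{|a-a'|\le\lambda_-^{-n}\}$. Integrate the $p$-th power of \eqref{eq:jump} over these sets, and then over the vertical translates of $\gamma$. With $\xi=\gamma'$ the common direction of the segments, we get on $\mathcal E_n$
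\[
\int_{|a|\le\lambda_-^{-n}}\int|\omega_n(x+a\xi)-\omega_n(x)|^p\,\dee x\,\dee a\ge c_*(s/8)^p\big(m\lambda_+^{-2}e^{-p\alpha}\big)^n .
\]
Take expectations, and use \eqref{eq:prob} and stationarity:
\[
S_p(|\xi|\lambda_-^{-n})\ge c_*(s/8)^p\big(q\,m\lambda_-\lambda_+^{-2}e^{-p\alpha}\big)^n=c_*(s/8)^p\lambda_-^{-\zeta_pn}.
\]
This holds for all even $n$ with $C_*\le n\le c_*\log(1/\nu)$. Since $S_p$ is nondecreasing, the proposition follows for suitable $\sigma$ and $\nu_0$ independent of $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
For the protocol of Proposition \ref{prop:prot}(i) we have $\log(1/q)\le C\log(1/\alpha)$. So \eqref{eq:zeta} is at most
\[
\frac{p\alpha+(1+3\eta)A+C\log(1/\alpha)}{(1-\eta)A},\qquad A=\frac b{4\alpha}.
\]
This gives (i), after renaming $\eta$ and taking $\alpha$ small.

If $d=0$, use the protocol of Proposition \ref{prop:prot}(ii). Then $1/q$ and $\lambda_+^2/(m\lambda_-)$ are bounded independently of $\alpha$, while $\log\lambda_-\ge\frac14\log(1/\alpha)$ for small $\alpha$. This gives (ii).
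\end{proof}

\section{The spectrum and intermittency}

\subsection{Proof of Corollary \ref{cor:spec}}

Averaging increments over $|y|\le1/N$ gives $\sum_{|k|\ge N}\E|\hat\omega(k)|^2\le CS_2(1/N)$. Since $|\hat u(k)|=|\hat\omega(k)|/|k|$, the upper bound follows from Theorem \ref{thm:upper}.

For the lower bound, let $\zeta=\zeta_2$ be as in Theorem \ref{thm:lower}(ii), with $\alpha$ so small that $\zeta\le\frac14$. For $1\le M<\nu^{-\sigma}$,
\[
Z(M):=\sum_k\min(1,|k|/M)^2\,\E|\hat\omega(k)|^2\ge\tfrac14S_2(1/M)\ge c_\alpha M^{-\zeta}.
\]
We show that a fixed fraction of $Z(M)$ comes from frequencies near $M$.

Let $\Pi_{\le M}$ and $\Pi_{>M}$ be the Fourier projections. Over a time at most $j$, advection by $u$ and diffusion do not increase the $L^2$ norm, and they increase the $\dot H^1$ norm by at most $e^{\Lambda j}$. Splitting $\omega_0$ at frequency $M$, we get for $D\ge1$
\[
\|\Pi_{>DM}\omega_j\|_2\le e^{-\alpha j}\|\Pi_{>M}\omega_0\|_2+\frac{e^{\Lambda j}}{DM}\big(\|\nabla\Pi_{\le M}\omega_0\|_2+jF\big).
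\]
Choose $j$ and then $D$ large, depending on $\alpha$. By stationarity, $\E\|\Pi_{>DM}\omega\|_2^2\le\frac12Z(M)+M^{-2}$. By \eqref{eq:Linfty}, the frequencies $|k|<M^{1-\zeta}$ contribute at most $C_\alpha M^{-2\zeta}$ to $Z(M)$. Hence, for $C_\alpha\le M<\nu^{-\sigma}$,
\[
\sum_{M^{1-\zeta}\le|k|\le DM}\E|\hat\omega(k)|^2\ge c_\alpha M^{-\zeta}.
\]
With $N=M^{1-\zeta}$ we conclude that
\[
\sum_{|k|\ge N}\E|\hat u(k)|^2\ge c_\alpha M^{-2-\zeta}\ge c_\alpha N^{-2-4\zeta}.
\]
Bounded values of $N$ follow by monotonicity. Decreasing $\sigma$ and $\nu_0$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:int}}

The bound on $S_p$ is Theorem \ref{thm:lower}(i) with $\eta=1$. For the median we use the logarithmic estimate of Crippa and De Lellis \cite{CDL}.

Since $\E f_n=0$ and $f_n$ is independent of the past, $\E\|\omega_n\|_2^2\le e^{-2\alpha}\E\|\omega_{n-1}\|_2^2+F^2$. Therefore $\E\|\nabla u_t\|_2^2=\E\|\omega_t\|_2^2\le C/\alpha$. Let $\mathcal M_t$ be the Hardy-Littlewood maximal function of $|\nabla u_t|$. Then $\E\|\mathcal M_t\|_1\le C\alpha^{-1/2}$, and
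\[
|u_t(x)-u_t(x')|\le C|x-x'|\big(\mathcal M_t(x)+\mathcal M_t(x')\big).
\]
The backward flow $X_s$ from time $0$ preserves area. So for $0<|y|\le r$ and $T>0$,
\[
\E\int\sup_{-T\le s\le0}\log\frac{|X_s(x+y)-X_s(x)|}{|y|}\,\dee x\le C\alpha^{-1/2}T .
\]
Take $T=c\sqrt\alpha\log(1/r)$ with $c$ small. By Markov's inequality, the two trajectories stay within distance $\sqrt r$ on $[-T,0]$ with $(\PP\times\dee x)$-probability at least $\frac34$. On this event \eqref{eq:FK} gives
\[
|\omega(x+y)-\omega(x)|\le C\alpha^{-1}\big(\sqrt r+e^{-\alpha T}\big)\le C_\alpha r^{c\alpha^{3/2}} .
\]
This proves the bound on $\operatorname{med}(r)$. \qed

\end{document}
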